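# The group determined by a group ring modulo $p^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p\ge 19$, it is shown that two finite $p$-groups whose group rings over $\mathbb Z/p^2\mathbb Z$ are isomorphic are themselves isomorphic.

*Key words and phrases:* Group ring, isomorphism problem, finite $p$-group, $p$-adic logarithm.

*MSC2020:* 16S34, 20C05, 20D15.

## 1. Introduction

A normal subgroup $R$ of a free group $F$ is recovered from the ideal $\mathfrak r=(R-1)\mathbb Z[F]$ as $F\cap(1+\mathfrak r)$, and the subgroups attached in this way to other ideals have long been studied ([4], [10]). A principal application of such identifications is to the isomorphism problem, where the group has to be recovered from the ring alone.

Roggenkamp and Scott [14] (see also Weiss [17]) proved that a finite $p$-group is determined by its group ring over $\mathbb Z_p$. By [5], one may replace $\mathbb Z_p$ by $\mathbb Z/p^m\mathbb Z$, with $m$ growing with the order of the group. The case $m=1$ is the modular isomorphism problem. Its answer is negative for $p=2$ [3], while for odd $p$ it is known only for special classes of groups ([7], [12], [16]). Margolis and Sakurai [9] showed that the groups of [3] are distinguished over $\mathbb Z/4\mathbb Z$. We prove that, apart from small primes, $m=2$ always suffices.

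**Theorem 1.1.** *Let $p\ge19$, and let $G,H$ be finite $p$-groups. If $(\mathbb Z/p^2\mathbb Z)[G]\cong(\mathbb Z/p^2\mathbb Z)[H]$, then $G\cong H$.*

The proof starts from the induced isomorphism in characteristic $p$. Its lifting is used only once, in Proposition 3.2(ii). We do not settle the case $m=1$ (see Section 8), or the primes below $19$.

Section 3 reduces the problem to normal subgroups which are central products of two-generator groups. Sections 4 and 5 compare their derived subgroups. In Section 6 the isomorphism is converted into a free module of rank one for an abelian group, and then into a permutation representation. This yields the group isomorphism in Section 7. The logarithms of Section 2 are modelled on the integral logarithm of Oliver and Taylor [11]. The doubling in Sections 6 and 7 adapts the Cayley parametrization and the polar decomposition from the theory of forms.

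Throughout, $p\ge19$, $k=\overline{\mathbb F}_p$, and $W$ is the Witt ring of $k$. We write ${}^gx=gxg^{-1}$ and $[x,y]=x^{-1}y^{-1}xy$. For a normal subgroup $A$, the ideal generated by $A-1$ in the group algebra under discussion is denoted by $\mathfrak a$. If $A$ is central and elementary abelian, then $1$ is the only group element in $1+\mathfrak a^2$.

## 2. Logarithms

**Lemma 2.1.** *For a finite abelian $p$-group $\Delta$ there is an $\operatorname{Aut}\Delta$-equivariant retraction $\rho:(k\Delta)^\times\to\Delta$. For elementary abelian $A\le\Delta$ it satisfies $\rho(1+\mathfrak a)\le A$ and $\rho(1+\mathfrak a^2)=1$.*

**Proof.** Let $d:W\Delta\to W\Delta\otimes\Delta$ be the derivation $dg=g\otimes g$. Let $\lambda:W\Delta\to\mathbb Z_p$ be the coefficient of $1$, followed by a $\mathbb Z_p$-linear retraction $W\to\mathbb Z_p$. For a lift $\tilde u$ of $u$, put
$$\rho(u)=(\lambda\otimes1)(\tilde u^{-1}d\tilde u).$$
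Two lifts differ by a factor $\exp(py)$, and $(\lambda\otimes1)d=0$. So $\rho$ is a well-defined equivariant retraction.

The groups $1+\mathfrak a$ and $1+\mathfrak a^2$ are generated by elements $1+x$ with $x=\alpha gy$. Here $\alpha$ is a scalar, $g\in\Delta$, and $y$ is a product of $m\ge1$, respectively $m\ge2$, factors from $A-1$. In $\sum\pm x^{n-1}dx$, the terms with $p\nmid n$ are exact. For $p\mid n$,
$$x^{n-1}dx=x^n\otimes g+\alpha^ng^ny^{n-1}dy .$$
The last term has its second tensor factor in $A$, and it vanishes if $m\ge2$. Further, $\lambda(x^n)=0$ unless $g^n\in A$. Finally, $y^n$ is divisible by $n$, and by $pn$ if $m\ge2$. $\Box$

**Lemma 2.2.** *Let $\mathcal Z$ be a commutative $W$-order, and let $\mathfrak i\subset\mathcal Z/p$ be an ideal generated by elements of square zero. If $y\in\mathcal Z$ reduces into $\mathfrak i^j$, $j\geq 1$, then $\log(1+y)\equiv y$ modulo $(p,\mathfrak i^{j+1})$. In particular, $\log(1+y)\in p\mathcal Z$ only if $y\in p\mathcal Z$.*

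**Proof.** Modulo $p$, the element $1+y$ is a product of elements $1+y_i$ with $y_i\in\mathfrak i^j$ and $y_i^2=0$. For these, $\log(1+y_i)\equiv y_i\pmod p$. $\Box$

For a $p$-group $N$, the centre of $kN$ is the direct sum of $kZ(N)$ and the ideal $\mathfrak i$ spanned by the non-central class sums. Say that $N$ has *property* (C) if every non-central $g$ is conjugate to $ge$ for some central $e$ of order $p$. Each non-central class sum is then a multiple of some $(e-1)^{p-1}$.

Recall that if $\tau$ is a trace on a local $W$-order, then $\tau\log$ is a homomorphism on the principal units [11].

**Lemma 2.3.** *Let $N$ have property* (C). *A central unit $z$ of $kN$ which is a product of commutators has the form $d(1+y)$, with $d\in Z(N)\cap N'$ and $y\in\mathfrak i$.*

**Proof.** Write $z=z_0(1+y)$ with $z_0\in kZ(N)$, and lift both factors to central units of augmentation $1$, the first in $WZ(N)$. Let $\tau:WN\to WZ(N)$ be the projection. Then $\tau\log\tilde z\equiv0\pmod p$, so $\log\tilde z_0\in pWZ(N)$ by Lemma 2.2. Hence $z_0$ lifts to a torsion unit of $WZ(N)$ of augmentation $1$. Such a unit is a group element $d$ ([15], Chapter II). Passing to $k[N/N']$ gives $d\in N'$. $\Box$

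## 3. Reduction to central products

Let $G,H$ satisfy the hypothesis of Theorem 1.1. For $N\lhd G$ put $Z=Z(N)$ and $E=\Omega_1(Z)$. Stars denote the corresponding objects for $H$.

A *matching* consists of subgroups $N\lhd G$ and $N^*\lhd H$, an identification $G/N=H/N^*=Q$, and an isomorphism $\varphi:kN^*\to kN$, subject to two conditions.

1. Modulo $\mathfrak e^{p-2}kG$, the map $\varphi|_{N^*}$ extends to a homomorphism $\theta$ from $H$ to the units, with $\theta(h)\in kN\,g$ whenever $g$ and $h$ have the same image in $Q$.
2. Modulo the same ideal, $\varphi$ is the restriction of an isomorphism $kH\to kG$ which lifts to $W/p^2$.

There is a matching with $N=G$. Call $g\in N$ *thin* if $|C_N(gE):C_N(g)|\le p$.

**Lemma 3.1.** *Suppose that $x\in N$ satisfies $1\ne[N,x]\le E$ and $[G,x]\le Z$. Suppose also that $x^p=1$, or that $x$ commutes with all thin elements. Then there is a matching with $C_N(x)$ in place of $N$.*

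**Proof.** The homomorphism $g\mapsto[g,x]$ grades $B=kN$ by $U=[N,x]$.

*Derivations.* We claim that a derivation of degree $u\ne1$ is the sum of an inner derivation and of derivations $s$ of degree $u$, each with $s(B)\subset\mathfrak a^{p-2}$ for some $A\le E$ of order at most $p^2$.

By Shapiro's lemma, it suffices to treat a cocycle $d:C_N(gE)\to kE$ with $[g,x]=u$. Here $C_N(gE)$ acts through the commutator homomorphism $\psi:C_N(gE)\to E$, and we may rename $\psi(x)$ as $u$. For $e\in E$, the element $d(e)$ is invariant, hence divisible by $(u-1)^{p-1}$. Since $xy\in yxE$,
$$(u-1)d(y)\equiv(\psi(y)-1)d(x)\pmod{(u-1)^{p-1}}.\tag{3.1}$$
If $x^p=1$, then $(u-1)^{p-1}d(x)=0$, and after subtracting a coboundary we have $d(x)=0$. Otherwise $g$ is not thin, so some $u'=\psi(y)$ lies outside $\langle u\rangle$. By (3.1) we can then arrange $d(x)\in(u'-1)^{p-1}kE$. In both cases (3.1) proves the claim, with $A=\langle u\rangle$ or $\langle u,u'\rangle$.

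*Conjugation of gradings.* Such an $s$ raises the $\mathfrak a$-adic filtration by $p-3$, and $\mathfrak a^{2p-1}=0$. Thus $1+ts+t^2s^2/2$ is an automorphism for $t\in k$. These and the inner automorphisms generate a smooth connected unipotent group $\mathcal U$, normalized by the group scheme $\mu=\operatorname{Spec}kU$. Every element of $\mathcal U(k)$ is inner modulo $\mathfrak e^{p-2}$.

Let $\mathfrak n\subset\operatorname{Lie}\mathcal U$ be the restricted Lie algebra generated by the derivations of non-trivial degree. It is an ideal of $\operatorname{Der}B$ and consists of nilpotent operators. For $\chi\in\operatorname{Hom}(U,\mathbb F_p)$, the grading derivation $\partial_\chi$ is central modulo $\mathfrak n$.

Identify $kN^*$ with $B$, and decompose $\partial_\chi$ for the grading by $N^*/\Phi(N^*)$. The components of non-trivial degree lie in $\mathfrak n$. The remaining component is $\partial'_\chi+\nu$, where $\partial'_\chi$ is the grading derivation of a homomorphism $N^*\to k$, and $\nu$ takes values in the square of the augmentation ideal. So $\nu$ is nilpotent, and it commutes with $\partial'_\chi$. Taking a suitable $p^m$-th power gives $\partial_\chi\equiv\partial'_\chi\pmod{\mathfrak n}$.

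This congruence determines $\partial'_\chi$. Hence $\partial'_\chi$ is additive in $\chi$ and equals its $p$-th power. We obtain an epimorphism $N^*\to U$, whose grading is a second section of $\mathcal U\rtimes\mu\to\mu$. Over an algebraically closed field, any two sections of an extension of a diagonalizable group by a smooth unipotent group are conjugate ([2], Théorème 5.1.1). After composing $\varphi$ with an element of $\mathcal U(k)$ and conjugating $\theta$, we may therefore assume that $\varphi$ is $U$-graded.

*The new matching.* Write $\theta(h)=bg$ with $b\in B/\mathfrak e^{p-2}$. Mapping to $kU$ shows that $h$ and $g$ act alike on degrees. So conjugation by $b$ preserves the grading. Changing $g$, assume that the component $b_1$ is a unit. Every $b_1^{-1}b_u$ is then central, and commutation with $x$ gives $(u-1)b_u=0$. Hence $b_u\in\mathfrak e^{p-3}$ for $u\neq1$. That ideal has square zero in the quotient, so $h\mapsto b_1g$ is again a homomorphism. Now restrict $\varphi$ to degree $1$. $\Box$

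A *block* is a non-abelian $p$-group $P=\langle w,b\rangle$ with cyclic derived subgroup $\langle c\rangle$. We choose the generators so that
$${}^bc=c,\qquad {}^wc=c^{r},\qquad r=1+q,\qquad |c|=qn,$$
where $q\ge p$ and $n$ are powers of $p$. The block is *twisted* if $n>1$. We have $|P:Z(P)|=|c|^2$ and $c\in\langle b^q\rangle Z(P)$. Every element outside $\Phi(P)$ has order $|c|$ modulo $Z(P)$.

**Proposition 3.2.** *Choose a matching with $|N|$ minimal, allowing $G$ and $H$ to be interchanged. Then:*

(i) *all elements of order $p$ in $N$ and $N^*$ are central, and $\varphi(\mathfrak e^*)=\mathfrak e$;*

(ii) *there is an isomorphism $E^*\to E$, $e^*\mapsto e$, with $\varphi(e^*)\equiv e\pmod{\mathfrak e^2}$;*

(iii) *each of $N,N^*$ is a central product of its centre and of blocks.*

**Proof.** (i) The elements $x$ with $x^p=1$ and $[N,x]\le E$ form a characteristic subgroup. It equals $E$, for otherwise Lemma 3.1 applies to one of them which is central in $G/E$. So $E$ is a maximal normal elementary abelian subgroup of $N$. By Alperin's theorem ([6], III.12.1), such a subgroup contains every element of order $p$ that centralizes it.

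By [1], the elements of order $p$ in $N/E$ are central as well. Let $E_2/E=\Omega_1(N/E)$. If $[g,y]\in E_2$, then $[g^p,y]=[g,y]^p=[g,y^p]$. By induction on $|N|$,
$$[g^{p^j},y]=1\iff[g,y]^{p^j}=1.\tag{3.2}$$
In particular $N$ has property (C). It follows that $\mathfrak e$ is generated by the central elements of $kN$ with $p$-th power zero, and so $\varphi(\mathfrak e^*)\subset\mathfrak e$. The group algebra determines the centre and the maximal rank of an elementary abelian subgroup ([8], §2.1). This proves (i). It also shows that the matching can be inverted.

(ii) Let $e_i$ be a basis of $E$. Since $\mathfrak i\subset\mathfrak e^2$, we have $\varphi(e^*)\equiv1+y\pmod{\mathfrak e^2}$, with $y=\sum(e_i-1)a_i$ and $a_i\in WZ$. Filter $WG$ by giving $E-1$ weight $1$ and $p$ weight $p-1$. By condition 2, there is a unit congruent to $1+y$ modulo weight $2$ whose $p$-th power lies in $1+p^2WG$. So $(1+y)^p-1$ has weight greater than $p$.

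Specialize $e_i$ to a primitive $p$-th root of unity, and the other basis elements to $1$. This gives $a_i^p=a_i$ in the local ring $k[Z/E]$. Thus $a_i\in\mathbb F_p$ there, and (ii) follows.

(iii) Let $o(g)$ be the order of $gZ$. The $p$-th power map embeds $E_2/E$ in $E$, so a thin element remains thin in $N/E$. By (3.2) and induction, $|N:C_N(g)|\le o(g)$ for thin $g$. By Lemma 3.1, every non-central $x$ with $[N,x]\le E$ fails to commute with some thin element.

If $N$ is non-abelian, take a thin $g$ with $o(g)=p^m$ maximal, and a thin $g'$ not commuting with $g^{p^{m-1}}$. Then $c=[g,g']$ has order $p^m$, and $N=C_N(g)\langle g'\rangle=C_N(g')\langle g\rangle$. Put $P=\langle g,g'\rangle$. We have $[g,c]=[g,g'^i]$ for some $i$, and reduction modulo $P'^p\gamma_3(P)$ gives $p\mid i$. The same holds with $g,g'$ interchanged. Hence $\gamma_3(P)\le P'^p\gamma_4(P)$, so $P'=\langle c\rangle$.

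The pair $(g,g')$ has $p^{2m}$ conjugates under $P$, and no more under $N$. Thus $N=PC_N(P)$. The group $C_N(P)$ inherits the properties just used, and we continue. The same argument applies to $N^*$. $\Box$

Fix this matching, and write $B=kN=kN^*$ and $N=ZP_1\cdots P_t$. Quotients of $N$ by subgroups of a group $P_j'$ have property (C). Put
$$D=N',\qquad Z_0=D\cap Z,\qquad N_0=C_N(D).$$

Let $P_j$ be twisted and $g\in G$. The cyclic non-central group $[{}^gw_j,N]$ is a product of subgroups of the groups $\langle c_i\rangle$, so it equals one of these subgroups. Hence $G$ permutes the twisted $\langle c_j\rangle$. If ${}^g\langle c_j\rangle=\langle c_{j'}\rangle$, then
$${}^gw_j=w_{j'}xx',\qquad x\in P_{j'}\cap N_0,\quad[x',P_{j'}]=1,\quad[x',N]\le Z.\tag{3.3}$$

## 4. Comparison of blocks

Fix a block $P=P_1$ of $N$, and put $C=c-1$.

**Proposition 4.1.** *There are a block $P^*$ of $N^*$, with the same $q$ and $n$, and a generator $c^*$ of its derived subgroup, such that*
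$$(c^*-1)B=CB,\qquad c^*\equiv c\pmod{C^{q-q/p}B}.$$

We call any such pair of generators $(c,c^*)$ *normalized*.

**Proof.** *Removing the other blocks.* Let $I$ be the radical of $B$. The space $V=I/(I^2+\mathfrak z)$ is the same for $N$ and $N^*$. The blocks decompose it into planes in two ways, $V=\bigoplus V_j=\bigoplus V_j^*$.

The subspaces which are sums of planes in both decompositions form a lattice. Let $V^+$ be its least member containing $V_1$, and $V^-$ its greatest member not containing $V_1$. Number the blocks so that $V_1^*\subset V^+$ and $V_1^*\not\subset V^-$, and put $P^*=P_1^*$. No member of the lattice then contains exactly one of $V_1,V_1^*$.

Consequently any $m$ of the planes $V_j,V_j^*$ with $j>1$ span at least $m$ dimensions modulo $V_1$, and also modulo $V_1^*$. By Rado's theorem on independent representatives [13], each of the two corresponding determinants is a non-zero multilinear function. Their product does not vanish at all $\mathbb F_p$-points. So there are $s_j\in P_j$ and $s_j^*\in P_j^*$, for $j>1$, which give a basis modulo $V_1$ and a basis modulo $V_1^*$.

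Put $S=\langle Z,s_2,\dots,s_t\rangle$, an abelian group. Let $k[PS][[z_2,\dots,z_t]]$ act on $B$, with $PS$ acting on the left and $z_j$ acting as right multiplication by $s_j^*-1$. Since $N'\le N^pZ$, a dimension count gives
$$\operatorname{gr}k[N/Z]=\bigotimes_jk[x_j,y_j]/(x_j^{|c_j|},y_j^{|c_j|}).\tag{4.1}$$
Thus $1$ generates $B$ under this action. It also generates $B$ under $S$, the $z_j$ and right multiplication by $P^*$, all of which commute with the action. So $B$ is the regular module of a quotient algebra $B^\circ$, and $P^*$ acts by right multiplications of $B^\circ$.

Either of $P,P^*$ generates $B^\circ$ together with central elements. Computing the commutator ideal of $B^\circ$ in both ways gives $(c^*-1)B=CB$. In particular $|c^*|=|c|$.

*Lifting.* The algebra $B^\circ$ is free over $k[PS]$ on some monomials in the $z_j$. By (4.1), its fibre over $k$ has associated graded ring $\bigotimes_{j>1}k[y_j]/(y_j^{|c_j|})$. So the fibre is defined by a regular sequence of $t-1$ elements. Express these elements in the monomial basis of $B^\circ$. The coefficients are central in $k[PS]$, hence lie in $kS$ modulo $C^{|c|-|c|/p}$.

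Lifting the resulting relations to $WS[[z]]$ gives a commutative algebra $\tilde R$, finite and free over $WS$. For a power $\ell$ of $p$ with $q\le\ell\le|c|$, put
$$\Lambda_\ell=(W[PS]\otimes_{WS}\tilde R)/(\Phi_\ell(c)),\qquad O_\ell=W[c]/(\Phi_\ell(c)),$$
where $\Phi_\ell$ is the cyclotomic polynomial. Then $\Lambda_\ell$ is a free left module over the discrete valuation ring $O_\ell$, and
$$\Lambda_\ell/p=B^\circ/C^{\ell-\ell/p}.$$
Let $\tau$ be the $\tilde R$-linear projection which keeps the elements of $PS$ that are central modulo $c^\ell$. It is a trace on $\Lambda_\ell$.

*The congruence.* Modulo $C^q$, the element $c$ is central. By Lemma 2.3 it equals $d^*(1+y)$, where $d^*$ is central in $N^*/\langle c^{*q}\rangle$ and $y$ is a combination of non-central class sums. Reduction modulo $C$ shows that $d^*\in\langle c^*\rangle$. Reduction modulo $C^p$ shows that $d^*$ generates this group. So $q^*\ge q$, and by symmetry $q^*=q$. Choose $c^*$ to represent $d^*$.

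The element $c^{-1}c^*-1$ now lies in an ideal of $\tau(\Lambda_q)/p$ generated by elements $(e-1)^{p-1}$ of square zero. Since $c^*$ is a product of commutators and $\log c=0$, a central lift of $c^{-1}c^*$ has logarithm divisible by $p$. Lemma 2.2 gives $c^*=c$ in $\Lambda_q/p$. $\Box$

It follows that $c^{*n}\equiv c^n\pmod{\mathfrak e^2}$. Thus congruence modulo $\mathfrak e^2$ identifies $Z_0^*$ with $Z_0$. The twisted blocks of $N$ and $N^*$ correspond bijectively, and $c_j^*\mapsto c_j$ extends this identification to $D^*=D$.

Put $\Pi=G\times_QH$. It acts on $B/\mathfrak e^{p-2}$ by $(g,h)m=gm\theta(h)^{-1}$. Suppose that ${}^gc_j=c_{j'}^m$ for a twisted block. Then ${}^hc_j^*\equiv c_{j'}^{*m}$ modulo $C_{j'}^{q-q/p}B+\mathfrak e^2$, so ${}^hc^*_j\in c_{j'}^{*m}\langle c_{j'}^{*q}\rangle$. Thus $\Pi$ permutes the normalized pairs of the twisted blocks.

Each of $N,N^*$ is transitive on the resulting identifications of $D^*$ with $D$. The stabilizer $\Pi_0$ of the chosen one therefore defines an identification $G/N_0=H/N_0^*=\bar Q$, and $\Pi_0=G\times_{\bar Q}H$.

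## 5. Spectral projectors

Let $(c,c^*)$ be a normalized pair for a twisted block. Put
$$h=|c|/p,\qquad\ell_i=qp^{2i},\qquad m_i=3\ell_i/p,\qquad\lambda_x=c^{1+qx},$$
and let $s$ be least with $\ell_s\ge|c|$.

We consider lattices over $O_\ell$ or $k[[C]]$ which lift $B$ modulo a power of $C$. Let $v$ be the valuation of operators on such a lattice, normalized by $v(C)=1$. The letter $\kappa$ denotes a lift of right multiplication by $c^*$.

Given orthogonal idempotents $\pi_x$, $0\le x<p^j$, let $x_{(i)}$ be the $i$-th $p$-adic digit of $x$, and put
$$\xi_i=\sum_xx_{(i)}\pi_x\quad(i<j),\qquad Y_i=\kappa^{p^i}\sum_x\lambda_{x\bmod p^i}^{-p^i}\,\pi_x\quad(i\le j).$$

**Proposition 5.1.** *On a $k[[C]]$-lattice lifting $B$, the operator $\kappa$ has spectral projectors $\pi_x$, $0\le x<p^s$, with sum $1$, such that*
$$v(\pi_x)\ge-3h,\qquad v(Y_s-1)\ge(p-3)h,$$
$$v(\xi_i)\ge-m_i,\qquad v(Y_i-1)\ge\ell_i-m_i\qquad(i<s).$$

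We need two lemmas.

**Lemma 5.2.** *Let $\mu_x$ be scalars with $v(\mu_x-\mu_y)\le L$ for $x\ne y$. Let $T,\pi_x^0$ be operators such that*
$$\sum\pi^0_x=1,\qquad v(\pi_x^0)\ge-3L,\qquad v((T-\mu_x)\pi_x^0)\ge10L.$$
*Then the spectral projectors $\pi_x$ of $T$ for the discs $v(z-\mu_x)>L$ have sum $1$, and*
$$v(\pi_x-\pi_x^0)\ge6L,\qquad v\Big(T-\sum\mu_x\pi_x\Big)\ge6L.$$
*If $T'$ is a second such operator, then for every $\Theta$*
$$v(\pi_x\Theta-\Theta\pi'_x)\ge v(T\Theta-\Theta T')-7L.\tag{5.1}$$

**Proof.** Put $R_0(z)=\sum\pi^0_x/(z-\mu_x)$. Where all $v(z-\mu_x)\le L+\delta$, we have $v(R_0)\ge-4L-\delta$ and $v((z-T)R_0-1)\ge9L-\delta$. So the resolvent $R$ exists there, and $v(R-R_0)\ge5L-2\delta$. Take the residues of $R-R_0$ and of $R(T\Theta-\Theta T')R'$ in each disc, and let $\delta\to0$. $\Box$

**Lemma 5.3.** *Put $\varepsilon=c^{\ell/p}-1\in\Lambda_\ell$. Suppose that $\log\gamma^{p^i}$ is independent, modulo $\varepsilon^e\Lambda_\ell$, of the lift $\gamma\in\Lambda_\ell$ of $c^*$. Then it lies in $\varepsilon^{e-1}\Lambda_\ell$.*

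**Proof.** Take for $\gamma$ a product of commutators, and put $\eta=\log\gamma^{p^i}$. Then $\tau\eta=0$. If $y$ lifts an element of $P^*$, then ${}^y\gamma=\gamma_1^{r'}$ for another lift $\gamma_1$ and some $r'\equiv1\pmod p$. So ${}^y\eta\equiv r'\eta\pmod{\varepsilon^e}$.

Suppose that $\eta\in\varepsilon^j\Lambda_\ell$ with $j\le e-2$. Then $\eta/\varepsilon^j$ is central modulo $\varepsilon^2$. Every non-central element $g$ of $PS/\langle c^\ell\rangle$ is conjugate to $gc^{\ell/p}$. Hence a central element of $\Lambda_\ell/\varepsilon^2$ killed by $\tau$ is killed by $\varepsilon$. Thus $\eta\in\varepsilon^{j+1}\Lambda_\ell$. $\Box$

**Proof of Proposition 5.1.** We prove the following two statements alternately.

$(A_i)$, for $1\le i\le s$. Put $L=\ell_{i-1}$. On $\Lambda_\ell$ for $\ell\ge pL$, and over $k[[C]]$, Lemma 5.2 applies to $T=\kappa^{p^{i-1}}$ and $\mu_x=\lambda_x^{p^{i-1}}$, $x<p^i$. The projectors refine those of $(A_{i-1})$, and $v(\xi_j)\ge-m_j$ for $j<i$.

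$(B_i)$, for $\ell_i\le|c|$. On $\Lambda_\ell$ for $\ell\ge\ell_i$, and over $k[[C]]$, we have $v(Y_i-1)\ge\ell_i-m_i$.

By Lagrange interpolation in the $\xi_j$, the bounds in $(A_i)$ give
$$v(\pi_x)\ge-(p-1)\sum_{j<i}m_j>-3L.$$
Statement $(B_0)$ is Proposition 4.1.

*$(B_i)$ and $(A_i)$ imply $(A_{i+1})$.* Put $\ell=\ell_i$, and work on $\Lambda_{p\ell}$, with $\kappa$ the right multiplication by a lift $\gamma$. Here $v(\varepsilon)=\ell$ and $v(p)=(p-1)\ell$. The operator $\log Y_i$ is right multiplication by $\log\gamma^{p^i}$.

By (5.1), a change of $\gamma$ changes $Y_i$ by an operator of valuation at least $(p-2)\ell$. In the logarithmic series the greatest loss occurs in the $p$-th term, and it is at most $(p-1)m_i<3\ell$. Lemma 5.3, with $e=p-5$, therefore gives $v(\log Y_i)\ge(p-6)\ell$.

The operator $Y=Y_i\exp(-\log Y_i)$ has finite order, and $v(Y-1)\ge\ell-m_i$. So its eigenvalues are among the $\zeta^j$, $0\le j<p$, where $\zeta=c^\ell$. Its projectors $\pi^{(j)}$ have valuation at least $-(p-1)m_i$. Let $\operatorname{Log}$ denote the logarithmic series truncated before degree $p$. Since $\operatorname{Log}\zeta^j\equiv j\operatorname{Log}\zeta\pmod{\varepsilon^p}$, the operator $\xi_i=\sum j\pi^{(j)}$ differs from $\operatorname{Log}Y/\operatorname{Log}\zeta$ by an integral operator. Thus $v(\xi_i)\ge-m_i$.

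The products $\pi_{x+jp^i}=\pi_x\pi^{(j)}$ satisfy the hypotheses of Lemma 5.2 with $L=\ell$, because $p-9\ge10$. After multiplication by $C^{3L}$, these hypotheses are congruences modulo a power of $C$ dividing $p$. They therefore pass to every lattice of higher level, on lifting the matrices $C^{3L}\pi_x$. The new spectral projectors differ from the lifted ones by operators of positive valuation, so the bounds persist. Refinement persists too, since commuting idempotents whose difference has positive valuation are equal.

*$(A_i)$ implies $(B_i)$.* Work on $\Lambda_{\ell_i}$, where $v(\varepsilon)=pL$. By Lemma 5.2, $Y_i$ is the $p$-th power of an operator congruent to $1$ modulo $C^{6L}$. Hence
$$v(Y_i-1)\ge6pL.\tag{5.2}$$
In this range the logarithm is an isometry. By (5.1), a change of $\gamma$ does not change $Y_i$ modulo $\varepsilon^{p-2}$. Lemma 5.3 gives $v(Y_i-1)\ge(p-3)pL=\ell_i-m_i$.

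To pass to a higher level, put $d=(p-1)pL$, and lift a projector to an operator $\pi^0$ as above. Then $v(T\pi^0-\pi^0T)\ge d-3L$ and $v((\pi^0)^2-\pi^0)\ge d-6L$. By (5.1), the corresponding projector $\pi$ at the higher level commutes with $\pi^0$ modulo $C^{d-10L}$. Put $\delta=\pi-\pi^0$. It follows that $v(\delta^3-\delta)\ge d-13L$. Since $v(\delta)>0$,
$$v(\delta)\ge d-13L\ge\ell_i-m_i,$$
which proves $(B_i)$.

The bound for $Y_s$ is $(B_s)$ if $\ell_s=|c|$. Otherwise it follows from the computation (5.2), carried out over $k[[C]]$. $\Box$

Call $C$, $\;C^{m_i}\xi_i$ and $C^{m_i-\ell_i}(Y_i-1)$, for $i<s$, the *basic operators* of the pair $(c,c^*)$. They are integral and commute with each other. We choose the lattice and $\kappa$ to be free and linear over $k[[C]][E']$, where $E=\langle c^h\rangle\times E'$.

**Lemma 5.4.** *On $B/\mathfrak e^2$, an element of $\Pi$ carries the basic operators of a normalized pair to those of its image. Basic operators of different blocks commute there.*

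**Proof.** Give $C$ weight $1$ and $E'-1$ weight $h$. Then $\mathfrak e^K$ is given by the weights $\ge Kh$. The proof of (5.1) is valid for this weight too. Suppose that a map $\Theta$ intertwines the actions of $c,c^*,E$ for two pairs modulo $\mathfrak e^K$, with $K\le p$. As $\ell_{s-1}\le h$, it intertwines the basic operators modulo $\mathfrak e^{K-8}$.

For the first assertion take $K=p-2$. For the second, apply the observation twice, with $K=p$ and then $K=p-8$. $\Box$

## 6. A permutation representation

Fix $a\in\{1,2\}$, and write $D$ additively. Let $\Gamma_0\le G\times G\times H\times H$ consist of the quadruples whose entries have the same image in $\bar Q$. Put $U_0=N_0^2\times N_0^{*2}$, and define
$$\epsilon_0:D^4\to D,\qquad\epsilon_0(d_1,d_2,d_3,d_4)=(d_1-d_3)-a^2(d_2-d_4).$$
Let $K_0=\ker\epsilon_0$. Let $L_0$ be generated by $D^4$ and the elements $(x^a,x,y^a,y^{-1})$ with $x\in N_0$, $y\in N_0^*$. The group $L_0/K_0$ is abelian.

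**Proposition 6.1.** *There is a subgroup $\Sigma\le\Gamma_0$ with $\Sigma L_0=\Gamma_0$ and $\Sigma\cap L_0=K_0$, such that:*

(i) *$\Sigma$ contains $(e,1,e^*,1)$ and $(1,e,1,e^*)$ for all $e\in E$;*

(ii) *for each $x\in Z$ with $x^p\in D$ there is $x^*\in Z^*$, independent of $a$, such that $(x,1,x^*,1)$ and $(1,x,1,x^*)$ lie in $\Sigma\,(E^2\times E^{*2})$.*

**Proof.** *Step 1: an enlarged group.* For each twisted block put
$$\alpha_j=(w_j^a,w_j,1,1),\qquad\alpha_j^*=(1,1,w_j^{*a},w_j^{*-1}).$$
These generate an abelian group $A$. Put $\Gamma_1=A\Gamma_0$. Then $A/(A\cap\Gamma_0)=\prod_j(\mathbb Z/n_j)^2$, with the exponents $(u_j,v_j)$ as coordinates.

For $t\in D^4$, let $\epsilon(t)$ be the function $\alpha\mapsto\epsilon_0(\alpha^{-1}t\alpha)$ on this quotient. Within one block, identify $t$ with its vector of exponents in $\mathbb Z_p^4$. Then $\epsilon(t)$ is the multiple of $c$ given by
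$$t_1r^{-au}-a^2t_2r^{-u}-t_3r^{-av}+a^2t_4r^{v}.\tag{6.1}$$
We also use the coordinates $x=(x_1,x_2)$ defined by $1+qx_1=r^{a(u-v)}$ and $1+qx_2=r^{u+v}$.

For $m\le3$, let $\mathcal F_m$ consist of the functions $\sum f_{ii'}\binom ui\binom v{i'}$ in which $q^{\max(1,\,d+1-m)}$ divides $f_{ii'}$ whenever $d=i+i'\ge1$. The functions (6.1) lie in $\mathcal F_1$. We need three facts.

(F1) A function $F\in\mathcal F_3$ equals $F(0)+q\Phi(x)$, where $\Phi$ is a restricted power series over $\mathbb Z_p$ whose reduction has degree at most $3$. In particular, $F$ has period $n$ modulo $|c|$.

(F2) If $F\in\mathcal F_3$ vanishes modulo $|c|$, then its first derivatives vanish modulo $qp^s$. Indeed, $f_{ii'}$ is divisible by $qn$ and by $q^{d-2}$, differentiation introduces denominators at most $d$, and $p^{2s}\le pn$.

(F3) Let $F_1,F_2\in\mathcal F_m$ have constant terms divisible by $q$. If $\nabla_vF_1\equiv\nabla_uF_2\pmod{|c|}$ for the difference operators $\nabla$, then modulo $|c|$ they are the two differences of a function in $\mathcal F_{m+1}$. This is read off from the coefficients.

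Let $\mathcal S$ be the group of $D$-valued functions $d+\sum_jF_j(u_j,v_j)c_j$, with $d\in D$ and $F_j\in\mathcal F_3$. The group $A$ acts on $\mathcal S$ by translation. The group $\Gamma_0$ acts on the values, and it permutes the coordinates by (3.3). The map $\epsilon:D^4\to\mathcal S$ is equivariant. Define
$$\Gamma^+=(\mathcal S\rtimes\Gamma_1)/\{\epsilon(t)^{-1}t:\ t\in D^4\}.$$

*Step 2: operators.* Let $(g_1,g_2,h_1,h_2)\in\Gamma_1$ act on $(B/\mathfrak e^2)^{\otimes2}$ by $(g_1,h_1)\otimes(g_2,h_2)$. We shall extend this action to $\Gamma^+$ on a quotient. First consider one twisted block and its $k[[C]]$-lattice $\tilde B$.

For $F(x)=(1+qx)^\sigma$, with $\sigma\in\mathbb Z_p$, put
$$t_F(x)=c^{F(x)}(\kappa\lambda_x^{-1})^{F'(x)/q},\qquad[F]=\sum_{x<p^s}\pi_x\,t_F(x).$$
We show below that $[F]$ is integral and congruent to $c$ modulo $C^2$. Let $e_1,e_2$ be these operators for $\sigma_1=(a-1)/2a$ and $\sigma_2=(1-a)/2$. Form the tensor product of two copies of $\tilde B$ over a power series ring, by identifying $e_1^{a^2}$ on the first copy with $e_2^{-1}$ on the second. It is again a lattice.

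On the image of $\pi_x=\pi_{x_1}\otimes\pi_{x_2}$, this identification says that a certain $\mathbf d(x)\in\mathbb Z_p^4$ acts trivially. Since
$$r^{-au}(1+qx_1)^{\sigma_1}=r^{-u}(1+qx_2)^{\sigma_2},\tag{6.2}$$
the function $\epsilon(\mathbf d(x))$ vanishes at $x$ together with its first derivatives. Complete $\mathbf d(x)$ to a basis of $\mathbb Z_p^4$ by
$$\mathbf c=(1,0,0,0),\qquad\mathbf k_1(x)=(1+qx_1,0,1,0),\qquad\mathbf k_2(x)=(0,1+qx_2,0,1).$$
For $F\in\mathcal F_3$, let $t_F(x)$ be the unique combination of these three vectors such that $\epsilon(t_F(x))$ and $F$ have the same value and first derivatives at $x$. Again put $[F]=\sum_x\pi_xt_F(x)$. Then $[F+F']=[F][F']$ and $[\epsilon(t)]=t$.

We claim that $[F]$ is a convergent series over $k$ in the basic operators, and that the series does not depend on the lattice. Let $[F]_i$ be defined like $[F]$, with $t_F(x\bmod p^i)$ in place of $t_F(x)$. Thus $[F]_0=t_F(0)$ and $[F]_s=[F]$. By (F1) and Taylor's formula,
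$$t_F(x+p^i\xi)-t_F(x)=A_0\,\ell_i\mathbf c+A_1\,p^i\mathbf k_1(x)+A_2\,p^i\mathbf k_2(x)+A_3\,qp^i\mathbf d(x).$$
For fixed $x$, each $A_\nu\in\mathbb Z_p$ is, modulo $p$, a polynomial of degree at most $3$ in $\xi$.

Hence $[F]_{i+1}/[F]_i$ is a product of operators $\vartheta^{A_\nu}$. In the first three factors $\vartheta$ is $c^{\ell_i}$ or a copy of $Y_i^{-1}$. So $\vartheta\equiv1\pmod{C^{\ell_i-m_i}}$ in the algebra of basic operators.

Write $A_\nu=A'+pA''$, with $A'$ of degree at most $3$ in $\xi$, and expand binomially. The projectors for the lower digits have a pole of order at most $6\ell_i/p^2$. So the $j$-th term of $\vartheta^{A'}$, for $j\ge1$, is divisible by $C$ to the power
$$j(\ell_i-4m_i)-6\ell_i/p^2\ \ge\ 6\ell_i/p.$$
Also $\vartheta^{pA''}-1$ is divisible by $C^{p(\ell_i-m_i)-6\ell_i}$.

In one variable only $A_0,A_1$ occur, so the claim is proved there, together with the congruence used above. The same estimate shows that $\sum\pi_x\mathbf d(x\bmod p^i)\equiv1\pmod{C^{6\ell_i/p}}$ on the tensor product. Its $qp^i$-th power is then congruent to $1$ modulo $C^{\ell_i}$. This handles the fourth factor and proves the claim.

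*Step 3: the module.* Suppose that $\epsilon(t)$ has value divisible by $|c|$ at $x$, and first derivatives divisible by $qp^s$ there. Then $t$ is a combination of $|c|\mathbf c$, $p^s\mathbf k_\nu(x)$ and $\mathbf d(x)$. By Proposition 5.1, it acts on the image of $\pi_x$ like an operator congruent to $1$ modulo $C^{(p-3)h}$. Consequently, modulo $C^{(p-9)h}$, the operator $[F]$ does not depend on the representatives $x$ of the classes modulo $p^s$. By (F2), it depends only on $F$ modulo $|c|$.

Now let $\gamma\in\Gamma_1$. By Lemma 5.4 and the claim, $\gamma$ carries $e_\nu$ and $[F]$ to the operators built from the conjugated normalized pairs. Changing the normalized pair of a block permutes the projectors and changes the representatives. Moreover, $\gamma$ multiplies the function (6.2) by a constant. So the new $e_1,e_2$ are one and the same power of the old ones modulo $C^{8h}$.

The two tensor products thus have a common quotient modulo $C^{8h}$. On it, the conjugate of $[F]$ and $[{}^\gamma F]$ agree after multiplication by $C^{6h}$, by their defining formulas. Therefore they agree modulo $C^{2h}$.

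Let $M$ be obtained from $B\otimes B$ in two stages. First factor out the square of the ideal of $E\times E$. Then take coinvariants for the elements $(z^{a^2},z,1,1)$, $z\in Z_0$, and for the operators $e_1^{a^2}\otimes e_2$ of the twisted blocks. Since $e_\nu^n$ acts as $c^n$, these generate a quotient of $D$. By the above and Lemma 5.4, $\Gamma^+$ acts on $M$.

*Step 4: an abelian subgroup.* For $y\in L_0$, put $F_y(\alpha)=\epsilon_0([y,\alpha])$. Its differences are $\epsilon([y,\alpha_j])$ and $\epsilon([y,\alpha_j^*])$. These have constant terms in $\langle c_j^{q}\rangle$, because $[x^a,w^a]\equiv[x,w]^{a^2}$ modulo $c^q$. By (F3), the components of $F_y$ lie in $\mathcal F_2$.

The elements $yF_y^{-1}\in\Gamma^+$ commute with $A$ and form a copy of $L_0/K_0$. Together with $A$ they generate an abelian group $\Delta$ of order $|N|^2/|D|$, and $\Delta\cap\mathcal S=D$. The subgroup $\Delta\mathcal S$ is normal in $\Gamma^+$, and $\Delta$ is the centralizer of $A$ in it.

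Let $\mathcal N$ be the normalizer of $\Delta$. We claim that
$$\Gamma^+=\mathcal S\mathcal N.\tag{6.3}$$
It suffices to treat an element $\gamma$ of $U_0$, or of the diagonal copy of $\Pi_0$. The conjugates ${}^\gamma\alpha_j,{}^\gamma\alpha_j^*$ have the form $F_1\delta_1,F_2\delta_2$. Here $F_1,F_2\in\mathcal F_2$ belong to a single block and vanish at $0$, while $\delta_1,\delta_2\in\Delta$ act as the unit translations of that block.

For $\gamma\in U_0$ this is clear. For $\gamma\in\Pi_0$ it follows from (3.3), because $F_y=0$ for $y=(x'^a,x',1,1)$ whenever $[x',N]\le Z$, and similarly for $N^*$.

The two conjugates commute, so (F3) gives a function in $\mathcal F_3$ which conjugates them to $\delta_1,\delta_2$. Doing this in each block, we find $F\in\mathcal S$ with ${}^{F\gamma}A\le\Delta$. Taking centralizers gives $F\gamma\in\mathcal N$, which proves (6.3).

Let $E_\Delta\le\Delta$ be the image of the elements $(e^a,e,f^{*a},f^{*-1})$ with $e,f\in E$. By Proposition 3.2(ii), it acts on $M$ like the left multiplications by $E\times E$, and $E_\Delta\cong E^2/\Omega_1(D)$. We claim that
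$$M\cong k\Delta/\mathfrak e_\Delta^2.\tag{6.4}$$
Each $[F]$ is congruent to $1$ modulo $C$, and $[1]\equiv c\pmod{C^2}$. So the $D$-coinvariants of $M$ form a quotient of $k[N/D\times N/D]$. On this algebra $\Delta$ acts by multiplication by the elements $x^a\otimes x$ and $y^{-a}\otimes y$, for $x\in N$ and $y\in N^*$. These span the cotangent space. Hence $M$ is a cyclic $k\Delta$-module.

For the dimension, first take coinvariants only for the $z\in\Omega_1(D)$. This gives dimension $|N/E|^2(1+\operatorname{rk}E_\Delta)$. The remaining coinvariants divide the dimension by at most $|D/\Omega_1(D)|$. This proves (6.4).

*Step 5: the permutation representation.* By (6.4), the generators of $M$ form a torsor under $(k\Delta/\mathfrak e_\Delta^2)^\times$, on which $\mathcal N$ acts. Push it forward along the retraction of Lemma 2.1. We obtain an $\mathcal N$-set $\mathcal X$ on which $\Delta$ acts regularly.

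The map $F\gamma\mapsto F(0)\gamma$ is a homomorphism from $\mathcal N\cap\mathcal S\Gamma_0$ to $\Gamma_0/K_0$. It is surjective by (6.3). Its kernel is $\mathcal T=\prod\mathcal T_j$, where $\mathcal T_j\cong(\mathbb Z/n_j)^2$ is generated by the functions $qu_jc_j$ and $qv_jc_j$.

We show that $\mathcal T$ has a fixed point. Fix $j$. The element $\omega=(w,w,w^*,w^*)$ centralizes $A$, so it lies in $\mathcal N$. For $y=(b,1,1,1)$ and for $y=(1,1,b^*,1)$, choose $F$ in block $j$ with $Fy\in\mathcal N$. These elements centralize $\Delta/\langle c\rangle$. They therefore act on $\mathcal X/\langle c\rangle$ by translations, and commute there.

Now $\omega$ fixes $A$ and raises $c$ to the power $r$. The element $Fy$ fixes $c$ and multiplies $\alpha_j,\alpha_j^*$ by powers of $c$. Modulo $q$, the exponents are $(\text{unit},0)$ for the first $y$ and $(0,\text{unit})$ for the second. So the two commutators $[\omega,Fy]$ generate $\mathcal T_j$. Thus $\mathcal T_j$ acts trivially on $\mathcal X/\langle c_j\rangle$.

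Choose $o\in\mathcal X$. An element $F\in\mathcal T_j$ moves $o$ by an element $d_F\in\langle c_j\rangle$, and moves $\delta o$ by $F(\delta)+d_F$. The map $F\mapsto d_F$ is a homomorphism killed by $n_j$, so $d_F\in\langle c_j^q\rangle$. We can therefore choose $\delta$ with $F(\delta)=-d_F$ for all $F\in\mathcal T$.

It follows that $\mathcal X^{\mathcal T}$ is a non-empty $\Gamma_0/K_0$-set on which $L_0/K_0$ acts regularly. Let $\Sigma$ be the stabilizer in $\Gamma_0$ of one of its points. The elements in (i) centralize $\Delta$ and act trivially on $M$, so they lie in $\Sigma$.

For (ii), put $d=x^p\in Z_0$. By Lemma 2.3, the isomorphism $kZ^*\to kZ$ induced by $\varphi$ takes $d^*$ to $d$. So $d^*=x^{*p}$ for some $x^*\in Z^*$, and $x^*\equiv x\pmod{\mathfrak e}$. The elements in (ii) then act on $M$ by units in $1+\mathfrak e_\Delta$. By Lemma 2.1, they act on $\mathcal X$ by elements of $E_\Delta$. $\Box$

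## 7. Proof of Theorem 1.1

Put $V=N_0/D$ and $V^*=N_0^*/D$. These are $\bar Q$-modules with commutator forms $\beta,\beta^*$ taking values in $D$. The radical of $\beta$ is the image $Z_V$ of $Z$. By Proposition 3.2(i), the power map $\xi:V[p]\to D/pD$ has as its kernel the image $E_V$ of $E$.

Give $\mathbb V=V\oplus V^*$ the form $\beta\oplus(-\beta^*)$, and put $\sigma=\operatorname{diag}(1,-1)$. In $U_0/D^4=\mathbb V^2$, the image of $L_0$ is $\{(ay,\sigma y)\}$. The image $\Sigma_V$ of $\Sigma\cap U_0$ is an invariant isotropic complement to it. Hence
$$\Sigma_V=\{(y_1,y_2)=(a(T+1)y,\ \sigma(T-1)y):y\in\mathbb V\},\qquad T=\begin{pmatrix}X&J'\\J&X'\end{pmatrix},$$
where $T$ is equivariant and skew-adjoint. We have two further facts.

(a) By Proposition 6.1(i) and (ii), $T$ interchanges $E_V$ with $E_{V^*}$ by $e\leftrightarrow e^*$. It interchanges $Z_V[p]/E_V$ with its counterpart by $x\leftrightarrow x^*$.

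(b) If $py=0$, then the two components of $y_1-a^2y_2$ have the same image under $\xi$. This follows on taking $p$-th powers, since $\Sigma\cap D^4=K_0$.

First take $a=1$. By (b), $\xi(Jy)=\xi(y)$ on $V[p]$. Together with (a), this shows that $J$ is injective, hence bijective. Use it to identify $V^*$ with $V$. Then $\beta^*(y,y')=\beta(Ry,y')$, where $R=J'J$ is equivariant and self-adjoint. The two radicals have the same order, so $R$ is invertible on $V/Z_V$.

Now take $a=2$, and from here on let $X,X',J,J'$ refer to this case. Let $\mathcal A$ be the finite ring generated by them and $R$. It preserves $E_V$ and $Z_V$. We claim that, modulo its radical,
$$X+3J=3,\qquad J'+3X'=1,\qquad R=1,\qquad X+9X'=0.\tag{7.1}$$
The first two relations hold on $E_V$ by (a), and on $V[p]/E_V$ by (b). They therefore hold on all composition factors of $V$. By (a), the last two hold on all composition factors of $Z_V$.

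On $V/Z_V$, the skew-adjointness of $T$ says that $X$ and $RX'$ are skew-adjoint for $\beta$, and that $J'=J^\dagger R$. So the image of $\mathcal A$ on $V/Z_V$ is closed under adjoints, and so is its radical. Modulo that radical, the first two relations give $1-3X'=(1+X/3)R$. Thus
$$R-3RX'=R^2+RXR/3 .$$
The self-adjoint parts give $R=1$, and the skew-adjoint parts then give $X+9X'=0$. This proves (7.1).

In particular $f=R^{-1/2}\in\mathbb Z_p[R]$ exists. It is an equivariant isometry $V\to V^*$, congruent to $1$ modulo the radical. The subgroup $\mathbb L=\{(y,-fy)\}$ of $\mathbb V$ is invariant and isotropic.

Write the elements of $\mathbb V^2$ as $(\delta,\delta)+(4\nu,\nu)$, with $\delta=(\delta_1,\delta_2)$. We claim that for $i=1,2$ the map
$$\Sigma_V\to V\oplus\mathbb V/\mathbb L,\qquad(y_1,y_2)\mapsto(\delta_i,\ \nu+\mathbb L),\tag{7.2}$$
is bijective. It is given by a matrix over $\mathcal A$, so we may compute using (7.1). For the parameter $(y,y^*)\in\mathbb V$, the condition $\nu\in\mathbb L$ becomes $y^*=-3y$. Each $\delta_i$ is then a unit multiple of $(6-X-9X')y=6y$. This proves the claim.

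Since $\mathbb L$ is isotropic, $\nu\mapsto(\nu^4,\nu)$ lifts it to a subgroup $\tilde{\mathbb L}$ of $\Gamma_0/K_0$. This subgroup is normalized by the diagonal image of $\Pi_0$. Let $\Pi_1\le\Pi_0$ consist of the elements whose diagonal image lies in $\Sigma\tilde{\mathbb L}$.

By (7.2), every element of $\Sigma$ can be multiplied by an element of $\Sigma\cap U_0$ so that its $\nu$-component falls in $\mathbb L$, with $\delta_1$ or $\delta_2$ prescribed. Also $\Pi_1$ contains all $(d,d)$ with $d\in D$. So $\Pi_1$ projects onto both $G$ and $H$.

If $(g,1)\in\Pi_1$, then (7.2) gives $g\in D$ and $(g,g,1,1)\in K_0$. Hence $g^3=1$, and so $g=1$. The same holds for $(1,h)$. Therefore $\Pi_1$ is the graph of an isomorphism $G\to H$. $\Box$

**Remark.** The proof works equally for an isomorphism of group rings over $W/p^2$. In particular, $\mathbb Z/p^2\mathbb Z$ may be replaced by any Galois ring of characteristic $p^2$.

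## 8. Example

We end by showing where the argument needs more than characteristic $p$. Let $G=\langle g\rangle\times\langle x\rangle$, with $|g|=p^2$ and $|x|=p$. The assignment
$$\varphi(g)=g,\qquad\varphi(x)=1+g(x-1)$$
defines an automorphism of $\mathbb F_p[G]$. The element $\varphi(x)$ is not congruent to a group element modulo $\mathfrak e^2$. By the proof of Proposition 3.2(ii), $\varphi$ does not lift to $\mathbb Z/p^2\mathbb Z$.

The computation in Lemma 2.1 gives $\rho\varphi(x)=1$. Thus, without the lifting, the retraction $\rho$ can turn an isomorphism of algebras into a non-invertible homomorphism of groups.
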